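\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem*{remark}{Remark}

\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\sdp}{\mathrm{xc}_{\mathrm{sdp}}}
\newcommand{\soc}{\mathrm{xc}_{\mathrm{soc}}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\clconv}{\overline{conv}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SC}{SC}

\begin{document}

\title{Split Closures of Conic Sets Require\\ Exponentially Large Conic Formulations}
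\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
One conic inequality captures all the cuts that a split disjunction yields on the second-order cone. We show that conic inequalities cannot compress the cuts from all split disjunctions in the same way, even with auxiliary variables. Our main result is that the matrix with entries $(a^\top x-b)(a^\top x-b-1)$, where $a,x\in\{-N,\ldots,N\}^{12}$ and $b$ is an integer, has positive semidefinite rank at least $N^{1/20}$. Hence, in a fixed dimension, the split closure and the integer hull of a spectrahedron can require semidefinite formulations of size exponential in the input length, although integer optimization takes polynomial time. It also follows that the semidefinite extension complexity of the cut polytope is $2^{\Theta(n)}$. For the second-order cone we prove two further bounds. The split closure of one convex quadratic constraint in $n$ integer variables can require semidefinite formulations of size $2^{\Omega(n/\log^2n)}$, and three integer variables suffice to force exponentially large conic quadratic formulations.
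\end{abstract}

\section{Introduction}

In a mixed-integer conic program one optimizes a linear function over the points with $x\in\Z^n$ of a set
\[
K=\{(x,y)\in\R^n\times\R^p:\;Ax+By-g\in\K\},
\]
where $\K$ is a closed convex cone. For $\pi\in\Z^n\setminus\{0\}$ and $\pi_0\in\Z$, all such points satisfy the \emph{split disjunction} $\pi^\top x\leq\pi_0\,\vee\,\pi^\top x\geq\pi_0+1$. They therefore belong to
\[
K^{\pi,\pi_0}:=\clconv\{(x,y)\in K:\;\pi^\top x\leq\pi_0\text{ or }\pi^\top x\geq\pi_0+1\}.
\]
An inequality valid for some $K^{\pi,\pi_0}$ is a \emph{split cut}. The intersection $\SC(K)$ of all these sets is the \emph{split closure} of $K$. A main attraction of nonlinear cuts is that one of them can replace infinitely many linear ones. This paper asks how far that economy extends: does $\SC(K)$, or the integer hull itself, have a small conic description?

For a single disjunction the picture is favorable. Dadush et al.~\cite{DDV}, Andersen and Jensen~\cite{AJ}, and Modaresi et al.~\cite{MKV} described $K^{\pi,\pi_0}$ by one conic quadratic inequality for cross-sections of the second-order cone. K{\i}l{\i}n\c{c}-Karzan and Y{\i}ld{\i}z~\cite{KKY} treated arbitrary two-term disjunctions on this cone by grouping the undominated linear cuts into convex inequalities, and their results were extended in \cite{YC,BK}. There is also encouraging evidence for closures. The split closure of a rational polyhedron is a polyhedron~\cite{CKS}, and that of a strictly convex body needs only finitely many disjunctions~\cite{DDV}. In fixed dimension, the integer hull of a rational polyhedron has polynomially many vertices~\cite{CHKM}, and integer optimization over a convex semialgebraic set takes polynomial time~\cite{KP}. Bhardwaj and Narayanan~\cite{BN} recently showed that the split closure of a tetrahedron can have exponentially many facets. They also showed that auxiliary variables restore polynomial size for every rational polyhedron of fixed dimension with at most two integer variables.

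Lower bounds for conic formulations with auxiliary variables are scarce. Fawzi~\cite{F} proved that the cone of $3\times3$ positive semidefinite matrices has no conic quadratic formulation, and Scheiderer~\cite{S} found convex semialgebraic sets with no semidefinite formulation. Lee et al.~\cite{LRS} proved that semidefinite formulations of the cut polytope have size $2^{\Omega(n^{2/13})}$, which is the strongest bound for this polytope that we are aware of. Dimension counts give lower bounds for generic polytopes of fixed dimension~\cite{GRT}, but they say nothing about a family specified by few bits.

In this paper we show that small conic descriptions of split closures do not exist in general. Our main result, Theorem~\ref{thm:main}, bounds the positive semidefinite rank of a matrix of split inequalities in twelve integer variables. It yields spectrahedra of fixed dimension whose split closures and integer hulls need semidefinite formulations of exponential size (Theorem~\ref{thm:fixed}). Linear optimization over these integer hulls takes polynomial time, so they are semidefinite counterparts of Rothvoss's result on linear formulations of the matching polytope~\cite{R}. The same matrix gives the optimal bound $2^{\Omega(n)}$ for the cut polytope (Corollary~\ref{cor:cut}), and a nearly exponential bound for a single second-order cone constraint (Theorem~\ref{thm:paraboloid}). A separate argument shows that conic quadratic formulations need exponential size already with three integer variables and one three-dimensional second-order cone (Theorem~\ref{thm:soc}).

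The proof of Theorem~\ref{thm:main} is short and uses elementary Fourier analysis. Its final contradiction comes from evaluating $t(t-1)$ at $t=\frac12$, an idea that goes back to Grigoriev's knapsack lower bound~\cite{G} and also underlies \cite{LRS}. Fourier estimates for integer inner products in low dimension were used by Hatami et al.~\cite{HHL} to bound discrepancy. The new step is to find a gap in the spectrum of a matrix-valued measure and to combine it with a count of negative eigenvalues.

Section~\ref{sec:prelim} fixes notation and recalls how formulations give matrix factorizations. Section~\ref{sec:main} states and proves Theorem~\ref{thm:main}. Section~\ref{sec:sdp} applies it to semidefinite formulations. Section~\ref{sec:soc} treats conic quadratic formulations with three integer variables. Proofs of standard facts are collected in the appendix.

\section{Preliminaries}\label{sec:prelim}

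\subsection{Notation and Assumptions}

We write $\K_2^n$ for the second-order cone in $\R^n$, with $\K_2^1=\R_+$, and $\Sym^r_+$ for the cone of real positive semidefinite $r\times r$ matrices. We set $\ip{A}{B}:=\tr(AB)$ and $\ee(\theta):=\exp(2\pi\mathrm{i}\theta)$. The symbol $\norm{\cdot}$ denotes the Euclidean norm of a vector and the Frobenius norm of a matrix. Fourier transforms are normalized by $\hat\psi(\xi)=\int\psi(x)\ee(-\xi^\top x)\,dx$.

A \emph{formulation} of a convex set $C$ over a cone $\K$ is a representation
\[
C=\{y:\;\exists u\text{ such that }H(y,u)=0,\;G(y,u)\in\K\}
\]
with affine maps $G$ and $H$. The number of auxiliary variables and the real coefficients are unrestricted. Let $\sdp(C)$ be the least $r$ for which $C$ has a formulation over $\Sym^r_+$. Let $\soc(C)$ be the least dimension of a product of second-order cones over which $C$ has a formulation. Either number is infinite if no such formulation exists. Several constraints can be merged into one block-diagonal constraint, so $\sdp(C)\leq\soc(C)$. Throughout, the parameters $N$ and $h$ are integers larger than a suitable absolute constant.

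\subsection{Properties of Conic Formulations}

Given finitely many points $y_i\in C$ and affine functions $\ell_j$ that are nonnegative on $C$, we call $M_{ij}=\ell_j(y_i)$ a \emph{slack matrix} of $C$. The \emph{psd rank} of a nonnegative matrix $M$ is the least $r$ such that $M_{ij}=\ip{A_i}{B_j}$ for some $A_i,B_j\in\Sym^r_+$. The next lemma is a form of the factorization theorem of \cite{FMPTW,GPT}.

\begin{lemma}\label{lem:factor}
Let $M$ be a slack matrix of a convex set $C$.
\begin{enumerate}[(i)]
\item If $\sdp(C)\leq r$, then $M$ has psd rank at most $r+1$.
\item If $\soc(C)\leq r$, then $M$ is a sum of $r+1$ matrices of psd rank at most $2$.
\end{enumerate}
\end{lemma}

We also need a normalization of the factors, of the kind introduced by Bri\"et et al.~\cite{BDP}.

\begin{lemma}\label{lem:scale}
If $M$ has psd rank at most $r$, then the factors $A_i,B_j\in\Sym^r_+$ can be chosen with $\tr A_i\leq r$ and $\tr B_j\leq\max M$, where $\max M$ is the largest entry of $M$. In particular, the matrices of a given format and psd rank at most $r$ form a closed set.
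\end{lemma}

\section{Deriving the Lower Bound}\label{sec:main}

\subsection{A Matrix of Split Inequalities}

Let $M_N$ be the matrix with rows indexed by $x\in\{-N,\ldots,N\}^{12}$, columns indexed by $(a,b)\in\{-N,\ldots,N\}^{12}\times\{-N^2,\ldots,N^2\}$, and entries
\begin{equation}\label{eq:M}
M_N(x;a,b):=(a^\top x-b)(a^\top x-b-1).
\end{equation}
The entries are nonnegative because $x$ satisfies the disjunction $a^\top x\leq b\,\vee\,a^\top x\geq b+1$. They are quadratic in $x$, so the ordinary rank of $M_N$ is at most $91$.

\begin{theorem}\label{thm:main}
For all sufficiently large $N$, the psd rank of $M_N$ is at least $N^{1/20}$.
\end{theorem}

Here is the plan. Given a factorization, we push the row factors forward under $x\mapsto a^\top x$ and obtain a measure on $\Z$ whose values are positive semidefinite matrices. For a well-chosen $a$, its Fourier transform is tiny on a long range of frequencies. This forces the low-frequency part of the measure to be almost positive semidefinite at most real points. But pairing the low-frequency part with a column factor reproduces the polynomial \eqref{eq:M}, which is negative at $a^\top x=b+\frac12$.

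\subsection{Positivity of the Low-Frequency Part}

The following proposition rests on the classical fact that a banded Toeplitz matrix differs from a circulant by a matrix of small rank.

\begin{proposition}\label{prop:lowpass}
Let $(s_x,Y_x)\in\R\times\Sym^r_+$ be a finite family, let $P>0$, and let $0\leq d<m$ be integers. Define
\[
G(j):=\sum_xY_x\,\ee(-js_x/P),\quad
F(\tau):=\sum_{|j|\leq d}G(j)\,\ee(j\tau/P),\quad
\delta:=\sum_{d<|j|<m}\norm{G(j)}.
\]
Fix $\tau_0\in\R$ and let $\tau_i:=\tau_0+iP/m$. Then the real symmetric matrix $F(\tau_i)+\delta I$ fails to be positive semidefinite for at most $rd$ residues $i$ modulo $m$.
\end{proposition}

\begin{proof}
Consider a function $\beta(\tau)=\sum_{l=0}^{m-d-1}\beta_l\,\ee(l\tau/P)$ with $\beta_l\in\C^r$. Since each $Y_x$ is positive semidefinite,
\[
0\leq\sum_x\beta(s_x)^*Y_x\,\beta(s_x)=\sum_{l,l'}\beta_l^*\,G(l-l')\,\beta_{l'}.
\]
By the Cauchy--Schwarz inequality, the terms with $l-l'=j$ contribute at most $\norm{G(j)}\sum_l\norm{\beta_l}^2$ in absolute value. Hence
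\begin{equation}\label{eq:toeplitz}
0\leq\sum_{|l-l'|\leq d}\beta_l^*\,G(l-l')\,\beta_{l'}+\delta\sum_l\norm{\beta_l}^2
=\frac1m\sum_{i=0}^{m-1}\beta(\tau_i)^*\big(F(\tau_i)+\delta I\big)\beta(\tau_i).
\end{equation}
To see the equality, note that $\beta^*(F+\delta I)\beta$ is a combination of the functions $\ee(j\tau/P)$ with $|j|<m$. Its average over the points $\tau_i$ is therefore its constant term.

The map $\beta\mapsto(\beta(\tau_0),\ldots,\beta(\tau_{m-1}))$ is injective, so its image has codimension $rd$ in $(\C^r)^m$. Suppose that for more than $rd$ indices $i$ there is a vector $v_i$ with $v_i^\top(F(\tau_i)+\delta I)v_i<0$. The tuples that are a multiple of $v_i$ at each such index, and zero elsewhere, form a subspace of dimension greater than $rd$. This subspace contains a nonzero element of the image, and that element violates \eqref{eq:toeplitz}.
\end{proof}

\subsection{Choosing the Direction}

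\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h:=\lfloor N^{1/20}\rfloor$ and suppose that $M_N$ has psd rank $r\leq h$. Set
\[
\sigma:=h^{19},\qquad P:=h^{35},\qquad d:=h^{17},\qquad m:=h^{19},
\]
and consider the submatrix given by
\[
x\in\cX:=\{-h^{20},\ldots,h^{20}\}^{12},\quad a\in\cA:=\{h^{15}+1,\ldots,2h^{15}\}^{12},\quad|b|\leq h^{34}.
\]
There $|a^\top x|\leq24h^{35}$, so the entries are at most $625h^{70}$. By Lemma~\ref{lem:scale} they can be written as $\ip{A_x}{B_{a,b}}$ with $A_x,B_{a,b}\in\Sym^r_+$ and
\begin{equation}\label{eq:traces}
\norm{A_x}\leq\tr A_x\leq h,\qquad\tr B_{a,b}\leq625h^{70}.
\end{equation}

We call an error \emph{negligible} if it is bounded by a function of $h$ alone that decays faster than every power of $h$. Let $w(x):=\sigma^{-12}\exp(-\pi\norm{x}^2/\sigma^2)$, a probability density on $\R^{12}$. If $g$ is a polynomial of degree at most two with coefficients at most $h^{100}$ in absolute value, and $\norm{\xi}_\infty\leq\frac12$, then
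\begin{equation}\label{eq:gauss}
\sum_{x\in\cX}w(x)g(x)\ee(-\xi^\top x)=\widehat{wg}(\xi)+\text{negligible}.
\end{equation}
Indeed, points outside $\cX$ have $\norm{x}>h\sigma$, so extending the sum to $\Z^{12}$ changes it negligibly. By Poisson summation the extended sum is $\sum_{z\in\Z^{12}}\widehat{wg}(\xi+z)$. The function $\widehat{wg}(\zeta)$ is $\exp(-\pi\sigma^2\norm{\zeta}^2)$ times a quadratic polynomial with coefficients $h^{O(1)}$. Since $\norm{\xi+z}\geq\frac12\norm{z}_\infty$, the terms with $z\neq0$ have a negligible sum.

For $a\in\cA$ and $j\in\Z$, define
\[
G_a(j):=\sum_{x\in\cX}w(x)A_x\,\ee(-j\,a^\top x/P).
\]
For $|j|<m$ and $a,a'\in\cA$, the vectors $ja/P$ and $j(a-a')/P$ have entries at most $2/h$ in absolute value. Thus \eqref{eq:gauss} applies to them.

\medskip
\noindent\emph{Step 1: a spectral gap.}
Fix $j$ with $d<|j|<m$. Consider the functions $x\mapsto\ee(j\,a^\top x/P)$, $a\in\cA$, in the space of functions on $\cX$ with weight $w$. By \eqref{eq:gauss} with $g=1$, their inner products are
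\[
\exp\big(-\pi\sigma^2j^2\norm{a-a'}^2/P^2\big)+\text{negligible}.
\]
As $\sigma d/P=h$, these are negligible for $a\neq a'$. There are $|\cA|=h^{180}$ functions, so their Gram matrix has operator norm at most $2$. Applying the resulting Bessel inequality to each entry of $A_x$, and using \eqref{eq:traces} and $\sum_{x\in\cX}w(x)\leq2$, we get
\[
\sum_{a\in\cA}\norm{G_a(j)}^2\leq2\sum_{x\in\cX}w(x)\norm{A_x}^2\leq4h^2.
\]
Summing over the at most $2m$ values of $j$, we find $a\in\cA$ with
\[
\sum_{d<|j|<m}\norm{G_a(j)}^2\leq8mh^{2-180}.
\]
Fix this $a$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:gap}
\delta:=\sum_{d<|j|<m}\norm{G_a(j)}\leq4mh^{1-90}=4h^{-70}.
\end{equation}

\medskip
\noindent\emph{Step 2: evaluation at half-integers.}
Let $F(\tau):=\sum_{|j|\leq d}G_a(j)\ee(j\tau/P)$. Fix an integer $b$ with $|b|\leq h^{34}$ and put $\tau:=b+\frac12$. Let $\kappa:=\sigma\norm{a}$, so that $\sqrt{12}\,h^{34}\leq\kappa\leq7h^{34}$, and let
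\[
\psi(s):=(s-b)(s-b-1)\,\kappa^{-1}\exp(-\pi s^2/\kappa^2).
\]
When $x$ has density $w$, the variable $a^\top x$ has density $\kappa^{-1}\exp(-\pi s^2/\kappa^2)$. Applying \eqref{eq:gauss} to the polynomial \eqref{eq:M} therefore gives
\[
\ip{G_a(j)}{B_{a,b}}=\hat\psi(j/P)+\text{negligible}\qquad(|j|\leq d).
\]
The function $\hat\psi(\theta)$ is $\exp(-\pi\kappa^2\theta^2)$ times a quadratic polynomial with coefficients $h^{O(1)}$, and $\kappa/P\geq3/h$. So $\sum_{|j|>d}|\hat\psi(j/P)|$ is negligible. By Poisson summation,
\[
\ip{F(\tau)}{B_{a,b}}=\sum_{j\in\Z}\hat\psi(j/P)\ee(j\tau/P)+\text{negligible}
=P\sum_{l\in\Z}\psi(\tau+lP)+\text{negligible}.
\]
For $l\neq0$ we have $|\tau+lP|/\kappa\geq|l|h/14$, so these terms have a negligible sum. The remaining term is
\[
P\psi(\tau)=-\frac{P}{4\kappa}\exp(-\pi\tau^2/\kappa^2)\leq-\frac{h}{28}\cdot\frac34,
\]
because $\tau^2/\kappa^2\leq\frac1{12}+o(1)$. Combining this with \eqref{eq:traces} and \eqref{eq:gap}, we obtain
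\[
\ip{F(\tau)+\delta I}{B_{a,b}}\leq-\frac h{40}+2500<0.
\]
Hence $F(b+\frac12)+\delta I$ is not positive semidefinite for any integer $b$ with $|b|\leq h^{34}$.

\medskip
\noindent\emph{Step 3: counting.}
Apply Proposition~\ref{prop:lowpass} with $s_x=a^\top x$, $Y_x=w(x)A_x$, and $\tau_0=\frac12$. Then $\tau_i=ih^{16}+\frac12$. By Step~2, positive semidefiniteness fails for every $i$ with $|i|\leq h^{18}$. These are $2h^{18}+1$ distinct residues modulo $m$, whereas the proposition allows at most $rd\leq h^{18}$. This contradiction shows that the psd rank is at least $h+1>N^{1/20}$.
\end{proof}

\section{When are Small Semidefinite Formulations Impossible?}\label{sec:sdp}

\subsection{Spectrahedra of Fixed Dimension}

Consider the usual relaxation of integer quadratic programming in twelve variables,
\[
K_N:=\left\{(x,X):\;\begin{pmatrix}1&x^\top\\x&X\end{pmatrix}\in\Sym^{13}_+,\quad X_{ii}\leq N^2\;\;(i=1,\ldots,12)\right\}.
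\]
It is a compact subset of $\R^{90}$ with input length $O(\log N)$. The variables $x$ are integer. The entries of $X$ may be declared either integer or continuous.

\begin{theorem}\label{thm:fixed}
Let $C\subseteq\SC(K_N)$ be a convex set that contains $(x,xx^\top)$ for all $x\in\{-N,\ldots,N\}^{12}$. Then $\sdp(C)\geq N^{1/20}-1$. In particular, this bound holds for the split closure of $K_N$, for every iterated split closure, and for the (mixed-)integer hull.
\end{theorem}

\begin{proof}
For integer $a$ and $b$, let
\[
\ell_{a,b}(x,X):=a^\top Xa-(2b+1)a^\top x+b(b+1).
\]
The inequalities $\ell_{a,b}\geq0$ are the split inequalities studied by Burer and Letchford~\cite{BL}. On $K_N$ we have $X\succeq xx^\top$, and so $\ell_{a,b}\geq(a^\top x-b)(a^\top x-b-1)$. Thus $\ell_{a,b}\geq0$ holds on both terms of the disjunction given by $(a,b)$, and hence on $C$. For $a=0$ it holds trivially. Since $\ell_{a,b}(x,xx^\top)=M_N(x;a,b)$, the matrix $M_N$ is a slack matrix of $C$. Now apply Lemma~\ref{lem:factor} and Theorem~\ref{thm:main}.
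\end{proof}

When all variables are integer, the integer hull of $K_N$ is a polytope with $N^{O(1)}$ vertices. Its semidefinite extension complexity is therefore $2^{\Theta(\log N)}$. Yet any rational linear function can be optimized over it in time polynomial in $\log N$ and the length of the objective~\cite{KP}.

Writing $x$ in binary gives the following consequence.

\begin{corollary}\label{cor:cut}
The correlation polytope $\conv\{yy^\top:\,y\in\{0,1\}^n\}$ and the cut polytope of the complete graph on $n+1$ vertices satisfy $\sdp=\Omega(2^{n/240})$. Hence their semidefinite extension complexity is $2^{\Theta(n)}$.
\end{corollary}

\begin{proof}
The two polytopes are linearly isomorphic and have $2^n$ vertices, so it suffices to prove the lower bound for the first. Let $L:=\lfloor n/12\rfloor$ and $N:=2^{L-1}-1$. Arrange $12L$ of the coordinates of $y$ as $y_{ij}$, and put $x_i:=\sum_{j=0}^{L-1}2^jy_{ij}-N$. Then $x$ is integer and takes every value in $\{-N,\ldots,N\}^{12}$. Since $y_{ij}=y_{ij}^2$, the expression \eqref{eq:M} is an affine function of $yy^\top$, and it is nonnegative at every vertex. So $M_N$ is a slack matrix of the polytope, and Lemma~\ref{lem:factor} and Theorem~\ref{thm:main} apply.
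\end{proof}

\subsection{A Single Second-Order Cone Constraint}

Next we consider the relaxation of convex quadratic integer minimization. For an integer matrix $E$ with $n$ columns, let $Q:=I+E^\top E$ and
\[
K_E:=\{(x,s)\in\R^n\times\R:\;s\geq x^\top Q^{-1}x\},
\]
with $x$ integer and $s$ continuous. This set is defined by one second-order cone constraint. Because it is unbounded, we state the result so that it also covers the relaxation obtained from $2^n-1$ specific disjunctions. That relaxation has a conic quadratic formulation of size $2^{O(n)}$ by \cite{MKV}.

\begin{theorem}\label{thm:paraboloid}
There is a constant $c>0$ with the following property. For all large $n$ there is a matrix $E$ with $n$ columns, at most $n$ rows, and entries in $\{0,\pm1,\pm2\}$, such that every convex set $C$ with
\[
\SC(K_E)\subseteq C\subseteq\bigcap_{\pi\in\{0,1\}^n\setminus\{0\}}K_E^{\pi,0}
\]
satisfies $\sdp(C)\geq2^{cn/\log^2n}$.
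\end{theorem}

We first relate the split closure near the origin to the Voronoi cell of a lattice.

\begin{lemma}\label{lem:voronoi}
Let $\ell_\pi(x,s):=(\pi^\top Q\pi)s-\pi^\top x$.
\begin{enumerate}[(i)]
\item For every $\pi\in\Z^n\setminus\{0\}$, the inequality $\ell_\pi\geq0$ is valid for $K_E^{\pi,0}$.
\item Suppose $v\in\R^n$ satisfies $\pi^\top v\leq\pi^\top Q\pi$ for all $\pi\in\Z^n$. Then, for every $\lambda>0$, the point $p_\lambda(v):=(\lambda v,\;\lambda+\lambda^2v^\top Q^{-1}v)$ lies in $\SC(K_E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $K_E$ we have $(\pi^\top Q\pi)s\geq(\pi^\top x)^2$. On both terms of the disjunction we have $(\pi^\top x)^2\geq\pi^\top x$. This proves (i).

For (ii), let $x:=\lambda v$ and consider a split $(\pi,\pi_0)$. The point lies in $K_E$, so we may assume $t:=\pi^\top x-\pi_0\in(0,1)$. With $z:=Q\pi/(\pi^\top Q\pi)$, the points $x-tz$ and $x+(1-t)z$ lie on the two hyperplanes of the split. They average to $x$ with weights $1-t$ and $t$. The corresponding average of their values under the form $Q^{-1}$ is
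\[
x^\top Q^{-1}x+\frac{t(1-t)}{\pi^\top Q\pi}.
\]
Now $t(1-t)$ is at most the distance from $\pi^\top x$ to $\Z$. Hence it is at most $|\pi^\top x|\leq\lambda\,\pi^\top Q\pi$. The average is therefore at most $x^\top Q^{-1}x+\lambda$, and so $p_\lambda(v)\in K_E^{\pi,\pi_0}$.
\end{proof}

The choice of $E$ below follows the method of Schymura et al.~\cite{SSW} for embedding $0/1$ polytopes in dual Voronoi cells.

\begin{proof}[Proof of Theorem~\ref{thm:paraboloid}]
Let $N:=2^{L-1}-1$. Take a circuit of AND and NOT gates whose inputs are twelve $L$-bit numbers $\xi_1+N,\ldots,\xi_{12}+N$ and whose outputs are the binary digits of all their pairwise products, squares included. By \cite{SS}, $O(L\log L\log\log L)$ gates suffice. Attach a NOT gate to every input bit.

Introduce a variable $y_0$, a variable for each input bit and each gate, and a second variable $y_g'$ for each AND gate $g$. Impose $y_g+y_i=y_0$ for a NOT gate $g$ with input $i$. Impose $y_i+y_j=2y_g+y_g'$ for an AND gate $g$ with inputs $i$ and $j$. For some $L=\Omega(n/\log^2n)$ this uses at most $n$ variables, and we add dummy variables to reach $n$. Write the equations as $Ey=0$.

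A $0/1$ solution with $y_0=0$ vanishes outside the dummy variables. A $0/1$ solution with $y_0=1$ records the computation on some input $\xi\in\Z^{12}$, and every $\xi\in\{-N,\ldots,N\}^{12}$ is recorded by some solution $\pi(\xi)$. Hence for each $(a,b)$ there is a vector $q_{a,b}\in\R^n$, zero on the dummy variables, such that
\[
q_{a,b}^\top y=(a^\top\xi-b)(a^\top\xi-b-1)
\]
whenever $y$ records $\xi$. In particular, $q_{a,b}^\top y\geq0$ at all $0/1$ solutions.

The function
\[
\pi^\top Q\pi-\mathbf{1}^\top\pi=\sum_i\pi_i(\pi_i-1)+\norm{E\pi}^2
\]
vanishes at the $0/1$ solutions, is at least $1$ at all other points of $\Z^n$, and grows quadratically. So for a sufficiently small $\mu>0$, the vector $v_{a,b}:=\mathbf{1}-\mu q_{a,b}$ satisfies the hypothesis of Lemma~\ref{lem:voronoi}(ii) for every column $(a,b)$ of $M_N$. For each $\lambda>0$, the numbers $\lambda^{-1}\ell_{\pi(\xi)}(p_\lambda(v_{a,b}))$ then form a slack matrix of $C$. As $\lambda\to0$ they converge to
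\[
\pi(\xi)^\top Q\pi(\xi)-\pi(\xi)^\top v_{a,b}=\mu M_N(\xi;a,b).
\]
By Lemmas~\ref{lem:factor} and \ref{lem:scale}, the psd rank of $M_N$ is at most $\sdp(C)+1$. Theorem~\ref{thm:main} completes the proof.
\end{proof}

\section{Do Conic Quadratic Inequalities Suffice for Three Integer Variables?}\label{sec:soc}

We now return to fixed dimension and use only the cone $\K_2^3$ and nonnegativity constraints. Let $\epsilon:=N^{-3}$, and let $e^0,e^1,e^2$ be the unit vectors of $\R^3$. Let $\cR$ consist of the eight vectors $\eta(e^0+\kappa e^i/N)$ with $\eta,\kappa\in\{\pm1\}$ and $i\in\{1,2\}$. For $y=(u,s)\in\K:=\K_2^3\times\R^{\cR}_+$, put
\[
Ry:=u_1e^0+\epsilon u_2e^1+\sum_{r\in\cR}s_rr,\qquad f:=\tfrac12e^0+\epsilon e^2.
\]
Our set is
\[
K:=\{(z,y)\in\R^3\times\K:\;z=f+Ry\},
\]
with $z$ integer and $y$ continuous. It has input length $O(\log N)$. We identify a point of $K$ with its component $y$.

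\begin{theorem}\label{thm:soc}
Every convex set $C$ with
\[
\SC(K)\subseteq C\subseteq\bigcap_{x\in\{0,\ldots,N\}^2}K^{(1,x_1,x_2),\,0}
\]
satisfies $\soc(C)\geq N^{1/3}$.
\end{theorem}

The set on the right has a conic quadratic formulation of size $O(N^2)$, obtained by treating each disjunction separately. The theorem says that no formulation improves on this by more than a fixed power.

\subsection{Describing Points of the Split Closure}

If the apex $y=0$ satisfies a split disjunction, then that disjunction leaves $K$ unchanged. Indeed, a point violating it lies between the apex and a farther point of the same ray that satisfies the other term. So let $\pi=(p,x_1,x_2)\in\Z^3$, let $\pi_0:=\lfloor\pi^\top f\rfloor$, and assume $\varphi:=\pi^\top f-\pi_0>0$. The disjunction reads $\pi^\top Ry\leq-\varphi\,\vee\,\pi^\top Ry\geq1-\varphi$. Define
\begin{align*}
\omega_\pi(y)&:=u_3\sqrt{p^2+\epsilon^2x_1^2}+\sum_{r\in\cR}s_r|\pi^\top r|,\\
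\Delta_\pi(y)&:=\omega_\pi(y)-(1-2\varphi)\pi^\top Ry-2\varphi(1-\varphi).
\end{align*}
The inequality $\Delta_\pi\geq0$ is one of the linear cuts given by the conic duality description in \cite{KKY}. We verify directly the two properties that we need.

\begin{lemma}\label{lem:axis}
The inequality $\Delta_\pi\geq0$ is valid for $K^{\pi,\pi_0}$. Conversely, if $y\in\K$ satisfies $u_1=u_2=0$, $s>0$, and $\Delta_\pi(y)\geq0$, then $y\in K^{\pi,\pi_0}$.
\end{lemma}

\begin{proof}
Let $T:=\pi^\top Ry$. On $\K$ we have $\omega_\pi\geq|T|$. Hence $\Delta_\pi\geq2\varphi(T-1+\varphi)\geq0$ when $T\geq1-\varphi$, and $\Delta_\pi\geq2(1-\varphi)(-T-\varphi)\geq0$ when $T\leq-\varphi$.

For the converse, choose a unit vector $\nu\in\R^2$ with $(p,\epsilon x_1)\,\nu=\sqrt{p^2+\epsilon^2x_1^2}$. Split $u$ into the two parts $\frac12u_3(\pm\nu,1)$, and split $s$ according to the sign of $\pi^\top r$. This gives $y=y'+y''$ with $y',y''\in\K$, where $U:=\pi^\top Ry'$ and $V:=-\pi^\top Ry''$ satisfy $U+V=\omega_\pi(y)$ and $U-V=T$. Both $U$ and $V$ are positive, since $s>0$ and $\cR$ is symmetric and spans $\R^3$. The condition $\Delta_\pi(y)\geq0$ is equivalent to $U/(1-\varphi)+V/\varphi\geq1$. So there is $\lambda\in(0,1)$ with $\lambda\leq U/(1-\varphi)$ and $1-\lambda\leq V/\varphi$. The points $y'/\lambda$ and $y''/(1-\lambda)$ satisfy the two terms of the disjunction, and $y$ is a convex combination of them.
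\end{proof}

\begin{proposition}\label{prop:slack}
Every set $C$ as in Theorem~\ref{thm:soc} has a slack matrix $M$, indexed by $x\in\{0,\ldots,N\}^2$ and by $(c,b)\in\{0,\frac1N,\ldots,1\}\times\{-2N,\ldots,2N\}$, such that
\[
t^2\leq M(x;c,b)\leq t^2+1,\qquad\text{where }t:=x_1-cx_2-b.
\]
\end{proposition}

\begin{proof}
Given $(c,b)$, set
\[
\rho_1:=-\frac{\epsilon c}8,\quad\rho_2:=\epsilon\Big(\frac{c^2}{16}-1\Big),\quad
g_0:=\frac{\epsilon^2(b^2+1)}8,\quad g_1:=-\frac{\epsilon^2b}4,\quad g_2:=\frac{\epsilon^2bc}4.
\]
Define $y=y(c,b)$ by $u:=(0,0,\frac14)$ and
\[
s_r:=\frac1{32}+\frac{g_0}8+\frac{\kappa N(g_i+\eta\rho_i)}4\qquad\text{for }r=\eta(e^0+\kappa e^i/N).
\]
Then $s_r=\frac1{32}+O(N^{-2})$ and $Ry=\rho_1e^1+\rho_2e^2$.

First let $\pi=(1,x_1,x_2)$ with $|x_1|,|x_2|\leq N$. Here $\varphi=\frac12+\epsilon x_2$ and $|\pi^\top r|=1+\kappa x_i/N$. Therefore
\[
\Delta_\pi(y)=\tfrac14\sqrt{1+\epsilon^2x_1^2}-\tfrac14+g_0+g_1x_1+g_2x_2+2\epsilon x_2(\rho_1x_1+\rho_2x_2)+2\epsilon^2x_2^2.
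\]
Since $1+\frac v2-\frac{v^2}8\leq\sqrt{1+v}\leq1+\frac v2$ for $v\geq0$, this gives
\begin{equation}\label{eq:slack}
t^2+1-\tfrac14N^{-2}\leq8\epsilon^{-2}\Delta_\pi(y)\leq t^2+1.
\end{equation}

Next we check that $\Delta_\pi(y)\geq0$ for all other $\pi$. As $\pi$ and $-\pi$ define the same splits, we may assume $p\geq0$. Let
\[
\bar\omega:=\tfrac14\sqrt{p^2+\epsilon^2x_1^2}+\tfrac18\sum_{i=1}^2\max\{p,|x_i|/N\},
\]
which is the value of $\omega_\pi$ when $u_3=\frac14$ and every $s_r$ equals $\frac1{32}$. We have $|\pi^\top Ry|\leq\epsilon(|x_1|+|x_2|)\leq8N^{-2}\bar\omega$. Hence
\[
\Delta_\pi(y)\geq\big(1-O(N^{-2})\big)\bar\omega-2\varphi(1-\varphi).
\]
If $p\geq2$, then $\bar\omega\geq1$. If $p=1$ and $\norm{x}_\infty\geq N+1$, then $\bar\omega\geq\frac12+\frac1{8N}$. In both cases $\Delta_\pi(y)\geq0$ because $2\varphi(1-\varphi)\leq\frac12$. If $p=0$, then $\bar\omega\geq|x_2|/(8N)$ and $2\varphi(1-\varphi)\leq2\epsilon|x_2|$, so again $\Delta_\pi(y)\geq0$.

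By Lemma~\ref{lem:axis}, every point $y(c,b)$ lies in $\SC(K)\subseteq C$. The functions $8\epsilon^{-2}\Delta_{(1,x_1,x_2)}$ with $x\in\{0,\ldots,N\}^2$ are nonnegative on $C$. The claim follows from \eqref{eq:slack}.
\end{proof}

\subsection{Covering by Rectangles}

The matrix $M$ approximates a slack matrix of the cone $\Sym^3_+$, so the remaining task is a quantitative relative of Fawzi's theorem~\cite{F}. By a \emph{rectangle} we mean the product of a set of rows and a set of columns. The next lemma uses a dyadic subdivision of angles, in the spirit of Ben-Tal and Nemirovski~\cite{BTN}.

\begin{lemma}\label{lem:cover}
Assign vectors $\alpha\in\R^2$ to the rows and $\beta\in\R^2$ to the columns of a matrix, all of norm at most $4N$. Then the entries with $|\alpha^\top\beta|\geq182$ can be covered by $O(\log^3N)$ rectangles on which $|\alpha^\top\beta|\geq7$.
\end{lemma}

\begin{proof}
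Write $\alpha=\norm{\alpha}(\cos\pi\theta,\sin\pi\theta)$ and $\beta=\norm{\beta}(\sin\pi\theta',-\cos\pi\theta')$. Let $D(\cdot)$ denote the distance to the nearest integer. Then
\[
2\norm{\alpha}\norm{\beta}D(\theta-\theta')\leq|\alpha^\top\beta|\leq\pi\norm{\alpha}\norm{\beta}D(\theta-\theta').
\]
For an entry with $|\alpha^\top\beta|\geq182$, choose integers $i,i'$ and $j\geq0$ such that
\[
2^i\leq\norm{\alpha}<2^{i+1},\quad2^{i'}\leq\norm{\beta}<2^{i'+1},\quad2^{-j-2}<D(\theta-\theta')\leq2^{-j-1}.
\]
Each of the three integers has $O(\log N)$ possible values, and $182\leq8\pi\cdot2^{i+i'-j-2}$. Partition $\R/\Z$ into sixteen equal arcs, and let $I$ and $I'$ be the arcs containing $2^j\theta$ and $2^j\theta'$. Since $D(2^j\theta-2^j\theta')>\frac14$, these arcs are at distance at least $\frac18$.

Take the rows with $\norm{\alpha}\geq2^i$ and $2^j\theta\in I$, and the columns with $\norm{\beta}\geq2^{i'}$ and $2^j\theta'\in I'$. This rectangle contains the given entry and depends only on $(i,i',j,I,I')$. On it we have $D(\theta-\theta')\geq2^{-j-3}$, and so $|\alpha^\top\beta|\geq2^{i+i'-j-2}\geq182/(8\pi)>7$.
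\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:soc}]
Suppose $\soc(C)<N^{1/3}$, and let $M$ be the matrix of Proposition~\ref{prop:slack}. Its entries are at most $16N^2$. Apply Lemma~\ref{lem:factor}(ii), normalize each summand by Lemma~\ref{lem:scale}, and split each $2\times2$ factor into two matrices of rank at most one. This gives
\[
M(x;c,b)=\sum_{k=1}^J\big(\alpha_k(x)^\top\beta_k(c,b)\big)^2
\]
with $J\leq8N^{1/3}$ and with vectors $\alpha_k,\beta_k\in\R^2$ of norm at most $4N$.

Extend all these functions to real $x\in[0,N]^2$ and $(c,b)\in[0,1]\times[-2N,2N]$ by rounding each coordinate down to its grid. Rounding changes $t=x_1-cx_2-b$ by at most $4$, so $|t|-4\leq\sqrt M\leq|t|+5$. Put $W:=200\sqrt J$. Call a pair $(x,(c,b))$ \emph{near} if $|t|\leq1$, and \emph{far} if $|t-W|\leq1$.

At a near pair, $|\alpha_k^\top\beta_k|\leq6$ for all $k$. At a far pair, $|\alpha_k^\top\beta_k|\geq(W-5)/\sqrt J\geq182$ for some $k$. By Lemma~\ref{lem:cover}, the far pairs are covered by $O(J\log^3N)$ measurable rectangles that contain no near pair. Since $W+1\leq N$, the set of far pairs has Lebesgue measure $2N^2$.

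Let $\cX\times\cL$ be one of these rectangles. For $c\in[0,1]$ and $b\in\R$, let $g(c,b)$ be the area of $\{x\in\cX:\,|x_1-cx_2-b|\leq1\}$. Then $g$ vanishes on $\cL$. So the far pairs in the rectangle have measure
\[
\int_{\cL}\big(g(c,b+W)-g(c,b)\big)\,dc\,db\;\leq\;\sqrt{4N}\;\norm{g(\cdot,\cdot+W)-g}_{L^2([0,1]\times\R)}.
\]
Let $\chi$ be the indicator function of $\cX$. The Fourier transform of $g$ in the variable $b$ is $\hat\chi(\theta,-c\theta)\sin(2\pi\theta)/(\pi\theta)$. We have $|\sin(2\pi\theta)/(\pi\theta)|\leq2$ and $|\ee(W\theta)-1|^2\leq4\pi W|\theta|$. The map $(\theta,c)\mapsto(\theta,-c\theta)$ is injective for $\theta\neq0$ and has Jacobian $|\theta|$. Two applications of Plancherel's theorem therefore give
\[
\norm{g(\cdot,\cdot+W)-g}_{L^2}^2\leq16\pi W\int_0^1\!\!\int_\R|\hat\chi(\theta,-c\theta)|^2\,|\theta|\,d\theta\,dc\leq16\pi WN^2.
\]
Thus each rectangle covers far pairs of measure at most $15N^{3/2}W^{1/2}$. It follows that
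\[
J\log^3N=\Omega\big(\sqrt{N/W}\big)=\Omega(N^{5/12}),
\]
which contradicts $J\leq8N^{1/3}$ for large $N$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:soc} concerns conic quadratic formulations only. We do not know whether split closures of second-order conic sets, or of polyhedra, always have polynomial-size semidefinite formulations in fixed dimension. Nor do we know the least number of variables for which Theorem~\ref{thm:main} holds with some positive exponent. It is at least two, since $\conv\{(x,x^2):\,x\in\Z,\,|x|\leq N\}$ has a linear formulation of size $O(\log N)$~\cite{BFMP}.
\end{remark}

\section{Appendix}

\subsection{Proofs of Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
For (i), take a formulation over $\K=\Sym^r_+$. For (ii), recall that $\K_2^3$ is linearly isomorphic to $\Sym^2_+$. The cone $\K_2^n$ with $n\geq3$ has a formulation over $n-2$ copies of $\K_2^3$, and one copy suffices for $n\leq2$. So in (ii) we may take a formulation over $\K=(\Sym^2_+)^r$.

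In either case, let $\mathbb F$ be the smallest face of $\K$ that contains all feasible values of $G(y,u)$. Some feasible value lies in the relative interior of $\mathbb F$, and $\mathbb F$ is self-dual in its linear span. Conic duality for the problem $\inf\{\ell_j(y):\,y\in C\}$ then gives $B_j\in\mathbb F$ and $\gamma_j\geq0$ such that
\[
\ell_j(y)=\ip{G(y,u)}{B_j}+\gamma_j
\]
for all feasible $(y,u)$. Choose $u_i$ with $(y_i,u_i)$ feasible, and set $A_i:=G(y_i,u_i)$. Then $M_{ij}=\ip{A_i}{B_j}+\gamma_j$. The constants $\gamma_j$ account for one additional $1\times1$ block.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
We may assume $M\neq0$. Restrict all factors to the sum of the ranges of the $A_i$, so that $\conv\{A_i\}$ contains a positive definite matrix. Let $\bar A$ maximize the determinant over $\conv\{A_i\}$. Replacing $A_i$ by $\bar A^{-1/2}A_i\bar A^{-1/2}$ and $B_j$ by $\bar A^{1/2}B_j\bar A^{1/2}$, we may assume $\bar A=I$. The first-order optimality condition gives $\tr A_i\leq\tr I\leq r$. Moreover, $\tr B_j=\ip{\bar A}{B_j}$ is a convex combination of entries of $M$. Padding with zeros restores the size $r$. Finally, along a convergent sequence of matrices the normalized factors are bounded, so a subsequence converges to a factorization of the limit.
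\end{proof}

\end{document}
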